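\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{knownlem}{Lemma}
\renewcommand{\theknownlem}{\Alph{knownlem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\overline{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\HS}{\mathtt{HS}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Loewner chains and quasiconformal extensions]{Loewner chains and quasiconformal extensions: an exact characterization}
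\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30C62; Secondary 30C35, 30C50, 42A50}
\keywords{Loewner chain; quasiconformal extension; Helson--Szeg\H{o} weight; coefficient problem}

\begin{document}

\begin{abstract}
The Loewner--Kufarev equation
$$
\frac{\de f_t(z)}{\de t}=z f_t'(z)\int_{\T}\frac{\zeta+z}{\zeta-z}\,d\rho_t(\zeta)
$$
generates every normalized univalent function $f=f_0$ on the unit disk from a family of probability measures $\rho_t$ on the circle. Becker, Betker and Hotta gave sufficient conditions for $f$ to have a quasiconformal extension. We prove a necessary and sufficient condition, with no loss in the constant: $f$ has a $k$-quasiconformal extension to the plane if and only if it is generated by measures for which the Hilbert transform has norm at most $\sqrt{(1+k)/(1-k)}$ on $L^2(\rho_t)$. Moreover, every $k$-quasiconformal extension comes from exactly one pair of an increasing and a decreasing Loewner chain satisfying Betker's inequality with the same $k$. As an application we determine, for every $k$, the sharp bound for the third coefficient of functions with a $k$-quasiconformal extension. It equals $k+(4+o(1))ke^{-1/k}$ as $k\to0$.
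\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Classical Loewner theory}

Let $\D$ be the unit disk, $\T$ its boundary, and $\cS$ the class of univalent functions $f(z)=z+a_2z^2+a_3z^3+\cdots$ on $\D$. A \textit{radial Loewner chain} is a family of univalent functions $f_t(z)=e^tz+\cdots$, $t\ge0$, with increasing images $f_t(\D)$. By the work of Loewner, Kufarev and Pommerenke (see \cite[Chapter 6]{Pom}), every $f\in\cS$ is the initial element of such a chain. The chains correspond bijectively to measurable families $(\rho_t)$ of probability measures on $\T$, the \textit{driving measures}, through
\begin{equation}\label{LK}
\de_tf_t(z)=zf_t'(z)\,p(z,t),\qquad p(z,t)=\int_\T\frac{\zeta+z}{\zeta-z}\,d\rho_t(\zeta).
\end{equation}
This parametric representation turns extremal problems on $\cS$ into control problems with a convex set of controls, and de Branges' proof of the Bieberbach conjecture rests on it. To obtain sharp results for a subclass of $\cS$ in the same way, one needs a set of driving measures that generates exactly that subclass.

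\subsection{Quasiconformal extension}

Throughout the paper $k\in[0,1)$ and $K:=(1+k)/(1-k)$. A sense-preserving homeomorphism $F\in W^{1,2}_{\rm loc}$ is \textit{$k$-quasiconformal} if $|\de_{\bar z}F|\le k|\de_zF|$ almost everywhere. Let $\cS_k$ be the class of those $f\in\cS$ which extend to a $k$-quasiconformal homeomorphism of $\C$.

In 1972 Becker \cite{Becker} proved that $f_0\in\cS_k$ whenever $|p-1|\le k|p+1|$. Twenty years later Betker \cite{Betker} brought in a second function $q$ and the decreasing chain given by
\begin{equation}\label{decr}
\de_tg_t(z)=-zg_t'(z)\,q(z,t),\qquad g_0=\id .
\end{equation}
He replaced Becker's condition by
\begin{equation}\label{Betker}
|p(z,t)-\overline{q(z,t)}|\le k\,|p(z,t)+q(z,t)|\qquad(z\in\D,\ \text{a.e. }t\ge0),
\end{equation}
and obtained the $k$-quasiconformal extension
\begin{equation}\label{Phi}
\Phi=f_0\ \text{ on }\D,\qquad \Phi\Big(1\big/\overline{g_t(\zeta)}\Big)=f_t(\zeta)\quad(\zeta\in\T,\ t\ge0).
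\end{equation}
Gumenyuk and Hotta \cite{GH17} found the chordal version of Becker's theorem. Hotta \cite{Hotta} then carried both criteria over to the general equation of \cite{BCD,CDG10},
\begin{equation}\label{general}
\de_tf_t(z)=(z-\tau(t))(1-\overline{\tau(t)}z)f_t'(z)\,p(z,t),
\end{equation}
where $\tau:[0,\infty)\to\overline\D$ is measurable, assuming that $p$ has values in a compact subset of the right half-plane. Gumenyuk and Prause \cite{GP} treated Becker's condition for \eqref{general} by holomorphic motions.

These are all sufficient conditions. Becker's condition generates only a proper part of $\cS_k$ \cite[\S5]{GP}, and this part misses the functions which maximize $|a_3|$ \cite{GH20}. If the constant is allowed to increase, then every $f\in\cS_k$ with $k<1/3$ has a Becker extension, by a theorem of Gumenyuk \cite{Gum}. The problem of finding a parametric representation of $\cS_k$ itself has had only a partial answer; see the introduction of \cite{GH20}. For the smaller class of Weil--Petersson quasicircles, a description by driving measures is due to Viklund and Wang \cite{VW}.

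\subsection{Main results}

Our first theorem solves this problem. We use the Hilbert transform on trigonometric polynomials in the form
$$
\mathcal H\Big(\sum_nc_n\zeta^n\Big):=\sum_{n\ge0}c_n\zeta^n-\sum_{n<0}c_n\zeta^n .
$$

\begin{defn}
A finite positive measure $\rho$ on $\T$ belongs to the \textit{Helson--Szeg\H{o} class} $\HS_k$ if
$$
\int_\T|\mathcal HT|^2\,d\rho\le K\int_\T|T|^2\,d\rho\qquad\text{for all trigonometric polynomials }T.
$$
\end{defn}

\begin{thm}\label{main1}
A function $f\in\cS$ belongs to $\cS_k$ if and only if it is the initial element of a radial Loewner chain whose driving measures belong to $\HS_k$ for almost all $t\ge0$.
\end{thm}

\begin{rem}
Thus the least maximal dilatation $K$ of an extension of $f$ to $\C$ equals
$$
\min\ \operatorname*{ess\,sup}_{t\ge0}\ \|\mathcal H\|^2_{L^2(\rho_t)\to L^2(\rho_t)},
$$
where the minimum is over all chains starting at $f$. By the Hunt--Muckenhoupt--Wheeden theorem \cite{HMW}, $f(\D)$ is a bounded quasidisk if and only if $f$ is generated by Muckenhoupt $A_2$ weights with uniformly bounded $A_2$ constants.
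\end{rem}

We deduce Theorem \ref{main1} from a stronger result, which describes the extensions themselves. A \textit{Herglotz function} is a function $p(z,t)$ that is holomorphic in $z\in\D$, locally integrable in $t\ge0$, and satisfies $\Re p\ge0$. Two Herglotz functions satisfying \eqref{Betker} form a \textit{$k$-pair}. The pair is \textit{normalized} if $p(0,t)=1$. Pairs that agree for almost all $t$ are identified.

\begin{thm}\label{main2}
Formulas \eqref{LK}, \eqref{decr} and \eqref{Phi} define a bijection from the set of normalized $k$-pairs onto the set of all $k$-quasiconformal homeomorphisms $\Phi$ of $\C$ with $\Phi|_\D\in\cS$.
\end{thm}

That a pair produces an extension is Betker's theorem. The new assertion is that every extension arises in this way, uniquely and with the same $k$. No regularity of $\Phi$ is assumed.

The Helson--Szeg\H{o} condition remains sufficient for equation \eqref{general}. Here the compactness hypothesis of \cite[Theorem 1.1]{Hotta} is not needed, and the extension is to the whole Riemann sphere $\CC$.

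\begin{thm}\label{main3}
Let $\tau:[0,\infty)\to\overline\D$ be measurable. Let $p$ be a Herglotz function such that, for almost all $t$, $\Re p(\cdot,t)$ is the Poisson integral of a measure in $\HS_k$. Then all elements of the evolution family and of the range-normalized Loewner chain associated with $(p,\tau)$ have $k$-quasiconformal extensions to $\CC$.
\end{thm}

For example, this applies with $K=C_2/C_1$ whenever $0<C_1\le\Re p\le C_2$.

Since Theorem \ref{main1} is exact, it can be used for sharp estimates. As recorded in \cite{GH20}, the sharp bound for $|a_n|$ in $\cS_k$ was known only for $n=2$. The case $n=3$ goes back to K\"uhnau and Niske \cite{KN}. Gumenyuk and Hotta \cite{GH20} answered a question of theirs by proving the first of the inequalities
$$
k+k(1+k)e^{1-1/k}<\max_{\cS_k}|a_3|\le k+(4+o(1))k^2 ;
$$
the second, for $k\to0$, is also in \cite{GH20}. Put
\begin{equation}\label{lambda}
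\lambda_k(b):=\max\Big\{-\int_\T(\cos2\theta+b\cos\theta)\,d\rho(e^{i\theta}) : \rho\in\HS_k,\ \rho(\T)=1\Big\}.
\end{equation}
This convex function is computed in terms of elliptic functions in Proposition \ref{elliptic}.

\begin{thm}\label{main4}
Let $0<k<1$ and $\alpha<1$. Then $\max_{\cS_k}|a_3-\alpha a_2^2|=\lambda_k(b)$, where $b$ is the unique positive solution of
\begin{equation}\label{root}
\int_b^\infty\frac{\lambda_k'(s)}{s^2}\,ds=\frac1{4(1-\alpha)} .
\end{equation}
In particular, $\max_{\cS_k}|a_3|=k+(4+o(1))\,k\,e^{-1/k}$ as $k\to0$.
\end{thm}

To prove Theorem \ref{main2} we look for Jordan curves on which $\Phi$ carries harmonic measure seen from $\infty$ to harmonic measure of the image curve seen from $0$. The corresponding pairs of Riemann maps are holomorphic disks with boundary on the graph of $w\mapsto\Phi(1/\bar w)$. For diffeomorphisms of the sphere, such disks were constructed by LeBrun and Mason \cite{LM} in their work on Einstein--Weyl geometry, and their nested families of disks suggested our approach. We do not use their results. We construct the curves for an arbitrary quasiconformal map, show that they are nested, and derive \eqref{Betker} from an area estimate in the ring between two of them.

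Section \ref{S2} contains background material. Section \ref{S3} proves sufficiency, following the approximation scheme of \cite{Hotta}. Section \ref{S4}, the main part of the paper, proves the converse. Theorem \ref{main4} is proved in Section \ref{S5}.

\section{Preliminaries}\label{S2}

We write $\D^*:=\CC\setminus\overline\D$, $\iota(z):=1/\bar z$ and $g^*:=\iota\circ g\circ\iota$. Normalized arc length on $\T$ is $m$, area is $dA$, and $P_z(\zeta):=(1-|z|^2)/|\zeta-z|^2$ is the Poisson kernel.

\subsection{Evolution families and Loewner chains}

A Herglotz function $p$ and a measurable $\tau:[0,\infty)\to\overline\D$ define the vector field
$$
G_p(z,t):=(z-\tau(t))(\overline{\tau(t)}z-1)\,p(z,t).
$$
Given $(p,q,\tau)$, the \textit{evolution family} $(\varphi_{s,t})$ and the \textit{reverse evolution family} $(\omega_{s,t})$, $0\le s\le t$, are the solutions of
$$
\de_t\varphi_{s,t}=G_p(\varphi_{s,t},t),\quad\varphi_{s,s}=\id,\qquad\qquad
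\de_s\omega_{s,t}=-G_q(\omega_{s,t},s),\quad\omega_{t,t}=\id .
$$
They are univalent self-maps of $\D$, and $\varphi_{s,t}=\varphi_{u,t}\circ\varphi_{s,u}$, $\omega_{s,t}=\omega_{s,u}\circ\omega_{u,t}$ for $s\le u\le t$; see \cite{BCD,CDG14}. The \textit{range-normalized} chain is the unique family of univalent functions with $f_s=f_t\circ\varphi_{s,t}$ and $f_0\in\cS$ whose images exhaust $\C$ or a disk centered at $0$. By \cite[Theorem 3.3]{CDG10} and its proof, there are M\"obius transformations $M_t$ of $\CC$ such that
\begin{equation}\label{limit}
f_s=\lim_{t\to\infty}M_t\circ\varphi_{s,t}\qquad\text{locally uniformly in }\D.
\end{equation}
If $\tau=0$ and $p(0,t)=1$, then $(f_t)$ is the radial chain \eqref{LK}, $M_t(z)=e^tz$, and $g_t=\omega_{0,t}$ is the unique solution of \eqref{decr}.

\subsection{Compactness and measurable selection}

We use the basic analytic properties of quasiconformal maps \cite{AIM,LV} and the following two standard facts.

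\begin{knownlem}[{\cite[\S II.5]{LV}}]\label{compact}
Let $F_n$ be $k$-quasiconformal homeomorphisms of $\CC$ which converge on a nonempty open set to an injective map. Then a subsequence converges uniformly in the spherical metric to a $k$-quasiconformal homeomorphism $F$ of $\CC$, and its inverses converge uniformly to $F^{-1}$.
\end{knownlem}

\begin{knownlem}[{\cite[\S I.4]{Par}}]\label{section}
A continuous surjection between compact metric spaces has a Borel right inverse.
\end{knownlem}

\subsection{Helson--Szeg\H{o} measures}

Since $|p+q|^2-|p-\bar q|^2=4\Re p\,\Re q$, inequality \eqref{Betker} is equivalent to
\begin{equation}\label{Betker2}
(1-k^2)\,|p-\bar q|^2\le4k^2\,\Re p\,\Re q .
\end{equation}
At a point where $p=1$ it implies $|q|\le K$.

The equivalence of (a), (b) and (c) below is the Helson--Szeg\H{o} theorem \cite{HSz} with its exact constant (see also \cite{CS}). We include the proof, and add the link (d) with Betker's inequality.

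\begin{lem}\label{HSlemma}
Let $p$ be holomorphic in $\D$ with $\Re p(z)=\int P_z\,d\rho$, where $\rho\ge0$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\rho\in\HS_k$.
\item[(b)] $|\int\phi\,d\rho|\le k\int|\phi|\,d\rho$ for all polynomials $\phi$ with $\phi(0)=0$.
\item[(c)] $\rho=u\,m$, and $|u-h|\le ku$ a.e.\ on $\T$ for some $h$ in the Hardy space $H^1$.
\item[(d)] $|p-\bar q|\le k|p+q|$ in $\D$ for some holomorphic $q$ with $\Re q\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $T=T_1+\overline{T_2}$, where $T_1,T_2$ are polynomials and $T_2(0)=0$. Then $\mathcal HT=T_1-\overline{T_2}$. Expanding the squares, and multiplying $T_1$ by unimodular constants, we see that (a) means
$$
2\Big|\int T_1T_2\,d\rho\Big|\le k\int(|T_1|^2+|T_2|^2)\,d\rho .
$$
This follows from (b). Conversely, it extends to the disk algebra by continuity. There each $\phi$ in (b) factors as $T_1T_2$ with $T_2(0)=0$ and $|T_1|=|T_2|$ on $\T$, by taking for $T_1$ the square root of the outer factor. So (a) and (b) are equivalent.

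Assume (b). The Hahn--Banach theorem gives $\nu\in L^\infty(\rho)$ with $|\nu|\le k$ such that $(1-\nu)\rho$ annihilates $\zeta^n$ for all $n\ge1$. By the F.\ and M.\ Riesz theorem $(1-\nu)\rho=h\,m$ with $h\in H^1$. This gives (c).

If holomorphic functions $h$ and $q$ are related by $p+q=2h/(1-k^2)$, then
\begin{equation}\label{identity}
|p-\bar q|^2-k^2|p+q|^2=\frac4{1-k^2}\Big(|\Re p-h|^2-k^2(\Re p)^2\Big).
\end{equation}
Assume (c). Taking Poisson integrals gives $|\Re p-h|\le k\Re p$ in $\D$, hence the inequality in (d). If $\Re p>0$, then $\Re q\ge0$ by \eqref{Betker2}. If $\Re p\equiv0$, then $h=0$ and $q=-p$. So (d) holds.

Assume (d). By \eqref{identity}, $|\Re p-h|\le k\Re p$ in $\D$. As $\int\phi(\zeta)h(r\zeta)\,dm=0$, the measures $\Re p(r\zeta)\,dm(\zeta)$ satisfy (b) for $r<1$. So does their weak limit $\rho$.
\end{proof}

\begin{lem}\label{partner}
If $p$ is as in Theorem \ref{main3}, there is a Herglotz function $q$ such that $(p,q)$ is a $k$-pair.
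\end{lem}

\begin{proof}
The pairs $(\tilde p,\tilde q)$ as in Lemma \ref{HSlemma}(d) with $\tilde p(0)=1$ form a compact metrizable space, because $|\tilde q(0)|\le K$. By Lemma \ref{section} we can choose $\tilde q$ as a Borel function of $\tilde p$. Write $p(\cdot,t)=x\tilde p+iy$, where $p(0,t)=x+iy$, with $\tilde p=1$ if $x=0$. Then $q(\cdot,t):=x\tilde q-iy$ has the required properties.
\end{proof}

\section{A general quasiconformal extension criterion}\label{S3}

\begin{defn}
Let $\varphi,\omega$ be univalent self-maps of $\D$. A $k$-quasiconformal homeomorphism $\chi$ of $\CC$ \textit{joins} $(\varphi,\omega)$ if $\chi=\varphi$ on $\D$ and $\chi^{-1}=\omega^*$ on $\D^*$.
\end{defn}

The aim of this section is the following statement and its consequences.

\begin{prop}\label{joining}
For every $k$-pair $(p,q)$, every measurable $\tau$ and all $s\le t$, there is a $k$-quasiconformal map joining $(\varphi_{s,t},\omega_{s,t})$.
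\end{prop}

\subsection{Approximation lemmas}

The first part of the next lemma is a familiar principle of quasiconformal surgery.

\begin{lem}\label{semigroup}
\textup{(i)} If $\chi_j$ joins $(\varphi_j,\omega_j)$ for $j=1,2$, then $\chi_2\circ\chi_1$ joins $(\varphi_2\circ\varphi_1,\omega_1\circ\omega_2)$. In particular it is $k$-quasiconformal.

\textup{(ii)} If the pairs $(\varphi_n,\omega_n)$ can be joined and converge locally uniformly to a pair $(\varphi,\omega)$ of univalent maps, then $(\varphi,\omega)$ can be joined.
\end{lem}

\begin{proof}
If $\chi_1(z)\in\D$, then $\chi_2$ is conformal at $\chi_1(z)$. If $\chi_1(z)\in\D^*$, then $\chi_1$ is conformal at $z$. The remaining set $\chi_1^{-1}(\T)$ has zero area. This proves (i), and (ii) follows from Lemma \ref{compact}.
\end{proof}

Let $\mathcal B$ be the separable Banach space of holomorphic functions $G$ on $\D$ with $(1-|z|)^2G(z)\to0$ as $|z|\to1$, normed by $\|G\|=\sup(1-|z|)^2|G(z)|$. A Herglotz function satisfies
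\begin{equation}\label{growth}
|p(z,t)|\le2|p(0,t)|/(1-|z|),
\end{equation}
so $t\mapsto G_p(\cdot,t)$ is a locally Bochner integrable map into $\mathcal B$.

\begin{lem}\label{gronwall}
Suppose that the vector fields of data $(p_n,q_n,\tau_n)$ converge to those of $(p,q,\tau)$ in $L^1([s,t];\mathcal B)$. Then $\varphi^n_{s,t}\to\varphi_{s,t}$ and $\omega^n_{s,t}\to\omega_{s,t}$ locally uniformly.
\end{lem}

\begin{proof}
Write $G_n,G$ for the fields of $p_n,p$. During $[s,t]$ the trajectories of $G$ starting in a given compact set stay in a disk $\{|w|\le r\}$, $r<1$. Fix $r'\in(r,1)$. As long as the corresponding trajectory of $G_n$ stays in $\{|w|\le r'\}$, Gronwall's inequality bounds the distance between the two by
$$
C\int_s^t\|G_n-G\|\,du\cdot\exp\Big(C\int_s^t\|G\|\,du\Big),\qquad C=C(r').
$$
This tends to $0$. In particular it is eventually smaller than $r'-r$, so the bound holds on all of $[s,t]$. The same proof applies to $\omega_{s,t}$, which is the flow of $G_q(z,s+t-u)$ from $u=s$ to $u=t$.
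\end{proof}

\subsection{The case when the data are constant}

We call $(p,q,\tau)$ \textit{regular} if it does not depend on time, $\tau\in\D$, and $p,q$ are holomorphic on $\overline\D$, have positive real parts there and satisfy \eqref{Betker}. The computation in the next proof is Betker's.

\begin{lem}\label{constant}
Proposition \ref{joining} holds for regular data.
\end{lem}

\begin{proof}
Conjugation by $M(z)=(z-\tau)/(1-\bar\tau z)$ replaces $\tau$ by $0$ and $(p,q)$ by $(1-|\tau|^2)(p,q)\circ M^{-1}$. Since $M$ commutes with $\iota$, we may assume that $\tau=0$.

Let $\delta=t-s>0$, and let $\varphi_u,\omega_u$ be the flows of $-zp(z)$ and $-zq(z)$. Both fields point strictly inwards on $\T$. Hence $(u,\zeta)\mapsto\varphi_u(\zeta)$ and $(u,\zeta)\mapsto\omega_u^*(\zeta)$ are diffeomorphisms of $[0,\delta]\times\T$ onto $\overline\D\setminus\varphi_\delta(\D)$ and $\overline{\D^*}\setminus\omega_\delta^*(\D^*)$, respectively. The formulas
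$$
\chi=\varphi_\delta\ \text{ on }\overline\D,\qquad
\chi(\omega_u^*(\zeta))=\varphi_{\delta-u}(\zeta),\qquad
\chi=(\omega^*_\delta)^{-1}\ \text{ on }\omega_\delta^*(\overline{\D^*})
$$
therefore define a piecewise smooth homeomorphism of $\CC$. For $\zeta=e^{i\theta}$,
$$
d\,\omega_u^*(\zeta)=\zeta(\omega_u^*)'(\zeta)\big(\overline{q(\zeta)}\,du+i\,d\theta\big),\qquad
d\,\varphi_{\delta-u}(\zeta)=\zeta\varphi_{\delta-u}'(\zeta)\big(p(\zeta)\,du+i\,d\theta\big).
$$
The real linear map sending $\bar q$ to $p$ and $i$ to $i$ is $w\mapsto\big((p+q)w+(p-\bar q)\bar w\big)/(2\Re q)$. By \eqref{Betker}, $\chi$ is $k$-quasiconformal.
\end{proof}

\subsection{The case when the data are measurable}

\begin{proof}[\textbf{Proof of Proposition \ref{joining}}]
By Lemmas \ref{constant} and \ref{semigroup}(i), the assertion holds for step functions with regular values. In general, for almost every fixed $u$ and for $0<r<1$, the triple
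$$
\big(p(rz,u)+1-r,\ \ q(rz,u)+1-r,\ \ r\tau(u)\big)
$$
is regular. By \eqref{growth} its two vector fields tend to $(G_p,G_q)(\cdot,u)$ in $\mathcal B\times\mathcal B$ as $r\to1$. A Bochner integrable function with values in the closure of a set is an $L^1$ limit of step functions with values in that set. Lemmas \ref{gronwall} and \ref{semigroup}(ii) finish the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main3}}]
By Lemma \ref{partner} and Proposition \ref{joining}, every $\varphi_{s,t}$ has a $k$-quasiconformal extension to $\CC$. By \eqref{limit} and Lemma \ref{compact}, so has every $f_s$.
\end{proof}

In the radial case we need Betker's theorem in the following form.

\begin{prop}\label{forward}
Let $(p,q)$ be a normalized $k$-pair and $\tau=0$. There are $k$-quasiconformal homeomorphisms $\Phi$ and $\Psi_t$, $t\ge0$, of $\CC$, all fixing $0$ and $\infty$, such that
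\begin{equation}\label{PsiT}
\Phi=f_0\ \text{ on }\D,\qquad\Psi_t=g_t^*\ \text{ on }\D^*,\qquad\Phi\circ\Psi_t=f_t\ \text{ on }\D .
\end{equation}
In particular $f_t$ and $g_t$ extend continuously to $\overline\D$ and \eqref{Phi} holds. Moreover, \eqref{Phi} determines $\Phi$ on all of $\C$.
\end{prop}

\begin{proof}
For $n\ge1$ let $t_j=j/n$, and let $\chi_j$ join $(\varphi_{t_{j-1},t_j},\omega_{t_{j-1},t_j})$ for $1\le j\le n^2$. By Lemma \ref{semigroup}, the maps
$$
\Phi_n:=e^n\,\chi_{n^2}\circ\dots\circ\chi_1,\qquad\Psi_{n,j}:=(\chi_j\circ\dots\circ\chi_1)^{-1}
$$
are $k$-quasiconformal and fix $0$ and $\infty$. On $\D^*$ we have $\Psi_{n,j}=g_{t_j}^*$. On $\D$ we have $\Phi_n=e^n\varphi_{0,n}$ and $\Phi_n\circ\Psi_{n,j}=e^n\varphi_{t_j,n}$. By Lemma \ref{compact}, a subsequence of $(\Phi_n)$ has a limit $\Phi$. Given $t$, take $j=\lfloor nt\rfloor$ and a further subsequence along which $\Psi_{n,j}$ has a limit $\Psi_t$. Then \eqref{PsiT} follows from \eqref{limit}.

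By Lemma \ref{compact} again, the parametrized curves $g_t^*|_\T=\Psi_t|_\T$ depend continuously on $t$. They start at $\T$. They tend to $\infty$ by Koebe's theorem, as $\Psi_t(\T)=\Phi^{-1}(\de f_t(\D))$. So their winding number about a given point of $\C\setminus\overline\D$ changes from $0$ to $1$, and one of them passes through that point.
\end{proof}

\section{From quasiconformal maps to Loewner chains}\label{S4}

In this section $\Phi$ is a $k$-quasiconformal homeomorphism of $\CC$ fixing $0$ and $\infty$. Relations \eqref{PsiT} suggest the following notion.

\begin{defn}
A quasiconformal homeomorphism $\Psi$ of $\CC$ fixing $0$ and $\infty$ is \textit{adapted} to $\Phi$ if $\Psi$ is conformal on $\D^*$ and $\Phi\circ\Psi$ is conformal on $\D$. We put
$$
a(\Psi):=\lim_{z\to\infty}\Psi(z)/z,\qquad r(\Psi):=(\Phi\circ\Psi)'(0).
$$
\end{defn}

An adapted map is automatically $k$-quasiconformal. If $\Psi$ is adapted, so is $\Psi(e^{i\theta}z)$, and this rotation multiplies both $a$ and $r$ by $e^{i\theta}$.

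\subsection{Existence of adapted maps}

We use the classical fixed point method for quasilinear Beltrami equations; compare \cite[Chapter 8]{AIM}.

\begin{lem}\label{existence}
For every $a>0$ there is an adapted map $\Psi$ with $a(\Psi)=a$.
\end{lem}

\begin{proof}
Suppose first that the Beltrami coefficient $\mu$ of $\Phi$ is smooth with compact support. By the chain rule we have to solve
\begin{equation}\label{quasilinear}
\de_{\bar z}\Psi=-1_\D\,(\mu\circ\Psi)\,\overline{\de_z\Psi}.
\end{equation}
Let $\mathcal C$ and $S$ be the Cauchy and Beurling transforms, so that $\de_{\bar z}\mathcal Ch=h$ and $\de_z\mathcal Ch=Sh$. Choose $d>2$ with $k\|S\|_{L^d\to L^d}<1$. For $u\in C(\overline\D)$, the contraction principle gives a unique $h_u\in L^d(\C)$ with
$$
h_u=-1_\D\,(\mu\circ u)\,\overline{(a+Sh_u)} .
$$
The map $u\mapsto h_u$ is continuous and has bounded range. The functions $\Psi_u(z):=az+\mathcal Ch_u(z)-\mathcal Ch_u(0)$ are uniformly H\"older continuous on $\overline\D$. By Schauder's theorem, $u=\Psi_u|_{\overline\D}$ for some $u$. Then $\Psi=\Psi_u$ solves \eqref{quasilinear}, and $\Psi(z)=az+O(1)$ is holomorphic for $|z|>1$. By Sto\"ilow factorization, $\Psi$ is a quasiconformal homeomorphism of $\C$ followed by an entire function. That function is injective near $\infty$, hence affine. So $\Psi$ is adapted.

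In general, choose smooth compactly supported $\mu_n\to\mu$ a.e.\ with $|\mu_n|\le k$. The corresponding maps $\Phi_n$, normalized to agree with $\Phi$ at $0,1,\infty$, converge uniformly to $\Phi$ \cite[\S5.3]{AIM}. Let $\Psi_n$ be adapted to $\Phi_n$ with $a(\Psi_n)=a$. Then $a\Psi_n^*|_\D$ lies in the compact class $\cS$. By Lemma \ref{compact} a subsequence of $(\Psi_n)$ converges, and the limit is the required map.
\end{proof}

\subsection{A comparison principle}

The next lemma shows that the domains $\Psi(\D)$ are nested. It is a degree argument, in the spirit of the fixed point index method of He and Schramm \cite{HeS}. The difficulty is that two quasicircles can meet in a very irregular set.

\begin{lem}\label{comparison}
Let $\chi$ be a quasiconformal homeomorphism of $\CC$ which fixes $0$ and $\infty$ and is conformal on
$$
U:=\big(\D\cap\chi^{-1}(\D)\big)\cup\big(\D^*\cap\chi^{-1}(\D^*)\big).
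$$
Then $\chi(\D)\subset\D$ or $\chi(\D)\supset\D$.
\end{lem}

\begin{proof}
Since $0,\infty\in U$, the function $\chi(z)/z$ is continuous, finite and zero-free on $\CC$. Let $L$ be a continuous logarithm of it. Then $L\in W^{1,2}(\CC)$, and $L$ is holomorphic on $U$.

\textbf{(a).} If $\Re L<0$ on $\D$, then $\chi(\D)\subset\D$. If $\Re L>0$ on $\D$, then $\chi(\T)$ misses $\D$, so $\chi(\D)\supset\D$. We may therefore assume that $\Re L(z_0)=0$ for some $z_0\in\D$. Then $z_0$ lies in a component $U_0\subset\D$ of $U$.

If $L$ is constant on $U_0$, then $|\chi(z)|=|z|$ on $\overline{U_0}$. Hence $U_0$ is closed in $\D$, so $U_0=\D$ and $\chi(\D)=\D$. Otherwise $L(U)$ contains a disk centered on the imaginary axis. We show that this is impossible.

\textbf{(b).} We use the coordinates $z=e^{x+iy}$ and $\chi(z)=e^{X+iY}$ on the cylinder $\R\times(\R/2\pi\mathbb Z)$. Let $J_L$ be the Jacobian of $L$ with respect to $(x,y)$, and put
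$$
E_\eps:=\{|\Re L|<\eps\},\qquad N_\eps:=E_\eps\setminus U=\{xX\le0,\ |x|+|X|<\eps\}.
$$
The Jacobian of a $W^{1,2}$ map from the sphere to the plane has integral zero. Apply this to the map obtained from $L$ by truncating its real part at $\pm\eps$. We get $\int_{E_\eps}J_L\,dx\,dy=0$. On the other hand, the integral over $E_\eps\cap U$ is at least the area of $L(E_\eps\cap U)$. By (a) there is $c>0$ such that
\begin{equation}\label{negative}
\int_{N_\eps}J_L\,dx\,dy\le-c\,\eps\qquad\text{for all small }\eps>0 .
\end{equation}

Let $J=X_xY_y-X_yY_x$, which is positive almost everywhere. Then $J_L=J+1-X_x-Y_y$. The inverse map $(X,Y)\mapsto(x,y)$ satisfies $x_X=Y_y/J$ a.e. A change of variables gives
\begin{equation}\label{cross}
-\int_{N_\eps}J_L\,dx\,dy\le\int_{N_\eps}X_x\,dx\,dy+\int_{\chi(N_\eps)}x_X\,dX\,dY .
\end{equation}

\textbf{(c).} We claim that $\limsup_{\eps\to0}\eps^{-1}\int_{N_\eps}X_x\,dx\,dy\le0$. For almost every $y$, the function $X(\cdot,y)$ is locally absolutely continuous. Fix such a $y$, and put $I_\eps(y):=\int1_{N_\eps}X_x\,dx$. On $[0,\eps]$ consider
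$$
\xi(x):=\max\{\min\{X(x,y),0\},\ x-\eps\}.
$$
For $x>0$, we have $\xi=X$ at the points of $N_\eps$, and $\xi=0$ or $\xi=x-\eps$ at the other points. Hence $1_{N_\eps}X_x\le\xi'$ almost everywhere, and
$$
\int_0^\eps1_{N_\eps}X_x\,dx\le\xi(\eps)-\xi(0)\le\min\{\eps,|X(0,y)|\}.
$$
Changing the signs of $x$ and $X$ gives the same bound on $[-\eps,0]$. So $I_\eps(y)\le2\eps$, and $I_\eps(y)\le0$ if $X(0,y)=0$. If $X(0,y)\ne0$, then the slice of $N_\eps$ at $y$ is empty for small $\eps$, and $I_\eps(y)=0$. Fatou's lemma, applied to $2-I_\eps/\eps$, proves the claim.

The last integral in \eqref{cross} is the same expression for $\chi^{-1}$, so the claim applies to it too. This contradicts \eqref{negative}.
\end{proof}

\subsection{Area estimates}

Let $d\Lambda(w):=dA(w)/(2\pi|w|^2)$, and for $z\in\D$ put
$$
R_z(w):=\frac{(1-|z|^2)\,|w|}{|z-w|\,|1-\bar zw|}.
$$
Both $\Lambda$ and $R_z$ are invariant under $\iota$. Also $R_z=P_z$ on $\T$, and $R_0=1$. The next lemma is a version of \eqref{Betker2} for a finite time step.

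\begin{lem}\label{ring}
Let $\chi$ join $(\varphi,\omega)$, where $\varphi(0)=\omega(0)=0$, and let $L$ be a continuous logarithm of $\chi(z)/z$ on $\CC$. Then for $z\in\omega(\D)$,
\begin{equation}\label{ring1}
(1-k^2)\,|L(z)-L(1/\bar z)|^2\le4k^2\int_{\D\setminus\varphi(\D)}R_z\circ\chi^{-1}\,d\Lambda\ \int_{\D\setminus\omega(\D)}R_z\,d\Lambda .
\end{equation}
Moreover $e^{L(0)}=\varphi'(0)$, $e^{L(\infty)}=\overline{\omega'(0)}$, and
\begin{equation}\label{ring2}
(1-k^2)\,|L(0)-L(\infty)|^2\le4k^2\,\Re L(0)\,\Re L(\infty).
\end{equation}
\end{lem}

\begin{proof}
The derivative $\de_{\bar w}L=\de_{\bar w}\chi/\chi$ vanishes a.e.\ outside the bounded set $W:=\D^*\cap\chi^{-1}(\D)$. We have $\chi(W)\subset\D\setminus\varphi(\D)$ and $\iota(W)\subset\D\setminus\omega(\D)$. Neither $z$ nor $1/\bar z$ lies in $\overline W$. By the Cauchy--Pompeiu formula, $L=L(\infty)+\mathcal C(\de_{\bar w}L)$, so
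$$
L(z)-L(1/\bar z)=\frac1\pi\int_W\frac{\de_{\bar w}\chi}{\chi}\,\frac{1-|z|^2}{(z-w)(1-\bar zw)}\,dA(w).
$$
The Cauchy--Schwarz inequality yields
$$
|L(z)-L(1/\bar z)|^2\le\frac1{\pi^2}\int_WR_z\frac{|\de_{\bar w}\chi|^2}{|\chi|^2}\,dA\ \int_W\frac{R_z}{|w|^2}\,dA .
$$
Now $(1-k^2)|\de_{\bar w}\chi|^2$ is at most $k^2$ times the Jacobian of $\chi$. Changing variables by $\chi$ in the first integral and by $\iota$ in the second gives \eqref{ring1}.

The values of $e^L$ at $0$ and $\infty$ are read off from the definition of joining. So \eqref{ring2} follows from the case $z=0$ and the classical inequality $\Lambda(\D\setminus\varphi(\D))\le-\log|\varphi'(0)|$, applied to $\varphi$ and to $\omega$. To verify the latter, note that $|z\varphi'/\varphi|^2$ has mean at least $1$ on each circle about $0$. Hence $\Lambda(\varphi(\{r<|z|<1\}))\ge\log(1/r)$. This image and $\D\setminus\varphi(\D)$ are disjoint subsets of an annulus $\{(1-o(1))r|\varphi'(0)|<|w|<1\}$. Let $r\to0$.
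\end{proof}

\begin{lem}\label{area}
Let $\varphi_\delta(z)=z\exp(-\delta p_\delta(z))$ be univalent self-maps of $\D$, where the holomorphic functions $p_\delta$ converge locally uniformly to $p$ as $\delta\downarrow0$. Then for each $z\in\D$,
$$
\limsup_{\delta\downarrow0}\frac1\delta\int_{\D\setminus\varphi_\delta(\D)}R_z\,d\Lambda\le\Re p(z).
$$
\end{lem}

\begin{proof}
By the Schwarz lemma $\Re p\ge0$, so $\Re p(z)=\int P_z\,d\rho$ with $\rho\ge0$. Let $\sigma_\delta$ be the measure $dA/(2\pi\delta)$ restricted to $\D\setminus\varphi_\delta(\D)$. Since $\varphi_\delta\to\id$, these sets shrink to $\T$. It suffices to show that the $\sigma_\delta$ have bounded mass and that each weak limit $\sigma$ satisfies $\sigma\le\rho$.

Fix $z\in\D$, and let $M_\delta$ be an automorphism of $\D$ sending $\varphi_\delta(z)$ to $0$. The domain $M_\delta(\varphi_\delta(\D))$ has conformal radius
$$
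D_\delta=\frac{(1-|z|^2)|\varphi_\delta'(z)|}{1-|\varphi_\delta(z)|^2}
$$
at $0$, so its area is at least $\pi D_\delta^2$. Therefore
$$
\int|M_\delta'|^2\,d\sigma_\delta\le\frac{1-D_\delta^2}{2\delta}\longrightarrow\Re(zp'(z))+\frac{1+|z|^2}{1-|z|^2}\Re p(z)=\int P_z^2\,d\rho .
$$
The last equality is checked directly for $p(z)=(\zeta+z)/(\zeta-z)$ and follows in general by integration. The case $z=0$ bounds the masses. Since $|M_\delta'(w)|\to(1-|z|^2)/|1-\bar zw|^2$ uniformly on $\overline\D$, we get $\int P_z^2\,d(\rho-\sigma)\ge0$ for all $z\in\D$. The kernels $P_r^2/\int P_r^2\,dm$ form an approximate identity as $r\to1$. Hence $\rho-\sigma\ge0$.
\end{proof}

\subsection{Proofs of Theorems \ref{main2} and \ref{main1}}

\begin{proof}[\textbf{Proof of Theorem \ref{main2}}]
By Proposition \ref{forward}, the map from pairs to extensions is well defined. Let $\Phi$ be $k$-quasiconformal on $\C$ with $\Phi|_\D\in\cS$, and put $\Phi(\infty)=\infty$.

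\textbf{(a).} \textit{For each $t\in\R$ there is exactly one adapted map $\Psi_t$ with $r(\Psi_t)=e^t$.}

Let $\Psi,\tilde\Psi$ be adapted, and put $\chi:=\tilde\Psi^{-1}\circ\Psi=(\Phi\circ\tilde\Psi)^{-1}\circ(\Phi\circ\Psi)$. These two expressions show that $\chi$ satisfies the hypothesis of Lemma \ref{comparison}. After exchanging $\Psi$ and $\tilde\Psi$ if necessary, $\chi(\D)\subset\D$, and hence $\chi^{-1}(\D^*)\subset\D^*$. Then $\chi$ is conformal on $\D$ and $\chi^{-1}$ is conformal on $\D^*$. Also $\chi$ is $k$-quasiconformal, because $\Psi$ is conformal on $\D^*$. Thus $\chi$ joins a pair $(\varphi,\omega)$ fixing $0$, with
$$
\varphi'(0)=r(\Psi)/r(\tilde\Psi),\qquad\overline{\omega'(0)}=a(\Psi)/a(\tilde\Psi).
$$
Both numbers have modulus at most $1$. Keeping only the real part on the left of \eqref{ring2}, we obtain
$$
0\le\frac1K\log\Big|\frac{a(\tilde\Psi)}{a(\Psi)}\Big|\le\log\Big|\frac{r(\tilde\Psi)}{r(\Psi)}\Big|\le K\log\Big|\frac{a(\tilde\Psi)}{a(\Psi)}\Big| .
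$$
So $\log|r|$ is an increasing bi-Lipschitz function of $\log|a|$. By Lemma \ref{existence} this function is defined on all of $\R$, hence it is onto. After a rotation we obtain $\Psi_t$. If $r(\Psi)=r(\tilde\Psi)$, then $\varphi=\id$ by the Schwarz lemma. In that case $\chi$ is conformal off $\T$, so $\chi=\id$. This proves uniqueness.

\textbf{(b).} \textit{The two chains.}

By (a), $\Psi_0=\id$. For $t\ge0$ define $f_t:=\Phi\circ\Psi_t|_\D$ and $g_t:=\Psi_t^*|_\D$. Then \eqref{Phi} holds. For $s<t$, the proof of (a) shows that $\chi_{s,t}:=\Psi_t^{-1}\circ\Psi_s$ joins
$$
\varphi_{s,t}:=f_t^{-1}\circ f_s\qquad\text{and}\qquad\omega_{s,t}:=g_s^{-1}\circ g_t .
$$
In particular $(f_t)$ is a radial Loewner chain. Put $\delta=t-s$, let $L$ be the logarithm of $\chi_{s,t}(z)/z$ with $L(0)=-\delta$, and define
\begin{equation}\label{quotients}
p_{s,t}(z):=-\frac{L(z)}\delta,\qquad q_{s,t}(z):=-\frac1\delta\,\overline{L\big(\iota(\omega_{s,t}(z))\big)}\qquad(z\in\D).
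\end{equation}
Since $\chi_{s,t}(\iota(\omega_{s,t}(z)))=\iota(z)$, we have
\begin{equation}\label{expform}
\varphi_{s,t}(z)=z\exp(-\delta p_{s,t}(z)),\qquad\omega_{s,t}(z)=z\exp(-\delta q_{s,t}(z)).
\end{equation}
So $p_{s,t}$ and $q_{s,t}$ are holomorphic with nonnegative real parts. We have $p_{s,t}(0)=1$, and \eqref{ring2} gives $|q_{s,t}(0)|\le K$. Hence these functions are locally bounded in $\D$, uniformly in $s$ and $t$. From $f_s=f_t\circ\varphi_{s,t}$ and $g_t=g_s\circ\omega_{s,t}$ we get
$$
f_t-f_s=\delta\,zf_t'\,p_{s,t}+O(\delta^2),\qquad g_t-g_s=-\delta\,zg_s'\,q_{s,t}+O(\delta^2),
$$
locally uniformly in $z$, $s$ and $t$. Thus $f_t$ and $g_t$ are locally Lipschitz in time. For almost every $s$, their time derivatives exist at all points of a countable dense subset of $\D$, and then locally uniformly by Vitali's theorem. For such $s$, the functions $p_{s,t}$ and $q_{s,t}$ converge locally uniformly as $t\downarrow s$. Their limits $p(\cdot,s)$ and $q(\cdot,s)$ define Herglotz functions with $p(0,s)=1$, and \eqref{LK} and \eqref{decr} hold.

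\textbf{(c).} \textit{Betker's inequality.}

Fix such an $s$ and a point $z\in\D$, and let $t\downarrow s$. By Lemma \ref{compact}, $\chi_{s,t}\to\id$ uniformly, since every subsequential limit joins $(\id,\id)$. For small $\delta$ we have $z\in\omega_{s,t}(\D)$, and by \eqref{quotients}
$$
\frac{L(1/\bar z)-L(z)}\delta=p_{s,t}(z)-\overline{q_{s,t}(\omega_{s,t}^{-1}(z))}\longrightarrow p(z,s)-\overline{q(z,s)} .
$$
The set $\D\setminus\varphi_{s,t}(\D)$ shrinks to $\T$, so $(R_z\circ\chi_{s,t}^{-1})/R_z\to1$ uniformly on it. Divide \eqref{ring1} by $\delta^2$ and apply Lemma \ref{area} to both maps in \eqref{expform}. This gives
$$
(1-k^2)\,|p(z,s)-\overline{q(z,s)}|^2\le4k^2\,\Re p(z,s)\,\Re q(z,s),
$$
which is \eqref{Betker2}. So $(p,q)$ is a normalized $k$-pair, and it generates $\Phi$.

\textbf{(d).} \textit{Uniqueness.}

Suppose that some normalized $k$-pair generates $\Phi$. The maps $\Psi_t$ given by Proposition \ref{forward} are adapted to $\Phi$ and satisfy $r(\Psi_t)=e^t$. By (a) they are determined by $\Phi$. Hence so are $(f_t)$ and $(g_t)$, and therefore $p$ and $q$ for almost all $t$.
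\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main1}}]
If $f\in\cS_k$, apply Theorem \ref{main2} to a $k$-quasiconformal extension of $f$. By Lemma \ref{HSlemma}, the driving measures of the resulting chain lie in $\HS_k$. The converse follows from Lemma \ref{partner} and Proposition \ref{forward}.
\end{proof}

\section{Proof of Theorem \ref{main4}}\label{S5}

Let $0<k<1$, and let $\mathcal P_k$ be the set of probability measures in $\HS_k$. By Lemma \ref{HSlemma}(b), it is convex, weakly compact, and invariant under rotations and complex conjugation. Its elements satisfy $|\int\zeta^n\,d\rho|\le k$ for $n\ne0$. Hence $\lambda_k$ is even, convex and $k$-Lipschitz.

\subsection{Linear extremal problems on $\mathcal P_k$}

\begin{lem}\label{dual}
Let $\phi\not\equiv0$ be bounded and holomorphic in $\D$, with $\phi(0)=0$. Then
$$
\min_{\rho\in\mathcal P_k}\int(k|\phi|+\Re\phi)\,d\rho=0 .
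$$
Consequently, if $k|\phi|+\Re\phi$ differs from $\lambda+b\cos\theta+\cos2\theta$ by at most $\eps$ a.e.\ on $\T$, then $|\lambda_k(b)-\lambda|\le\eps$.
\end{lem}

\begin{proof}
With $u,h$ as in Lemma \ref{HSlemma}(c), we have $\int\phi u\,dm=\int\phi(u-h)\,dm$. So the integral in the statement is nonnegative.

For equality put $\nu:=-k\bar\phi/|\phi|$, so that $|\arg(1-\nu)|\le\arcsin k$. Let $h$ be a zero-free holomorphic function whose argument is the Poisson integral of $\arg(1-\nu)$. Then $\sqrt{1-k^2}\,|h|\le\Re h$, so $h\in H^1$. The function $u:=h/(1-\nu)$ is positive a.e.\ on $\T$, and $u-h=\nu u$. Thus $u\,m\in\HS_k$ and $\int\phi u\,dm=-k\int|\phi|u\,dm$. It remains to normalize $u$.
\end{proof}

For $0\le b\le1/2$, take $x=b/(1+k)$ and $\phi=(1+kx^2/4)z^2+xz$. On $\T$ we have $|\phi|=1+kx^2/4+x\cos\theta+\frac12x^2\sin^2\theta+O(x^3)$. Lemma \ref{dual} gives
\begin{equation}\label{smallb}
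\lambda_k(b)=k+\frac{kb^2}{4(1+k)}+O(kb^3),
\end{equation}
with an absolute implied constant.

We now compute $\lambda_k$ exactly. Let $\wp,\zeta_W,\sigma_W$ be the Weierstrass functions \cite[Chapter 23]{DLMF} of a rectangular lattice with half-periods $\varpi_1>0$ and $\varpi_3\in i\R_{>0}$. Let $e_1>e_2>e_3$ be the values of $\wp$ at the half-periods, and scale the lattice so that $e_2-e_3=2$. Put $\gamma:=\arccos k$, and for $n\in\{0,1\}$ define
$$
v_0:=\frac\gamma\pi\varpi_1+n\varpi_3,\qquad c:=\frac\gamma\pi\zeta_W(\varpi_1)+n\zeta_W(\varpi_3),\qquad Z:=\zeta_W(v_0)-c .
$$
Write $\wp_0=\wp(v_0)$ and $\wp_0'=\wp'(v_0)$.

\begin{prop}\label{elliptic}
We have $\lambda_k(b)=\lambda$ for
\begin{equation}\label{param}
b=2(Z^2-\wp_0+e_1),\qquad\lambda=(2\wp_0+e_1)(Z^2+\wp_0-e_1)+2Z\wp_0'-1 .
\end{equation}
As the lattice and $n$ vary, $b$ takes every positive value except possibly $4(1-\gamma/\pi)^2$. So \eqref{param} determines $\lambda_k$.
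\end{prop}

\begin{proof}
\textbf{(a).} Consider
\begin{equation}\label{Fexp}
F(v):=e^{-cv}\frac{\sigma_W(v+v_0)}{\sigma_W(v)\sigma_W(v_0)}=\frac1v+Z+\frac{Z^2-\wp_0}2\,v+\cdots .
\end{equation}
Its poles are simple and lie at the lattice points. By Legendre's relation,
$$
F(v+2\varpi_1)=(-1)^nF(v),\qquad F(v+2\varpi_3)=e^{-i\gamma}F(v).
$$
By Liouville's theorem, these properties and the residue at $0$ characterize $F$. Hence $F(\bar v)=\overline{F(v)}$, and $Z$ is real.

The equation $\frac12(z+1/z)=-\wp(v)-e_1/2$ defines a holomorphic map $v\mapsto z$ of the strip $|\Im v|<|\varpi_3|$ onto $\D$. Its fibers are the sets $\{\pm v+2l\varpi_1:l\in\mathbb Z\}$. Put $X:=F'(v)$, $Y:=F'(-v)$ and $\psi:=X-Y$. The poles cancel, so $\psi$ is holomorphic on the closed strip. It is odd, and $\psi^2$ has period $2\varpi_1$. Therefore $\phi:=-\psi^2/(1-k^2)$ is a bounded holomorphic function of $z\in\D$, and $\phi(0)=0$.

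On the upper edge of the strip, $z=e^{i\theta}$ and $\bar v=v-2\varpi_3$. So $\bar X=e^{i\gamma}X$ and $\bar Y=e^{-i\gamma}Y$. With $Q:=e^{i\gamma}X^2+e^{-i\gamma}Y^2$ this gives $|\psi|^2=Q-2kXY$ and $\Re\psi^2=kQ-2XY$. Hence
$$
k|\phi|+\Re\phi=2XY .
$$
The addition formulas give
$$
F(v)F(-v)=\wp_0-\wp(v),\qquad\frac{F'(v)}{F(v)}=Z+\frac12\,\frac{\wp'(v)-\wp_0'}{\wp(v)-\wp_0}.
$$
Together with $\wp'^2=4\wp^3-(3e_1^2+4)\wp+\mathrm{const}$, they yield
$$
XY=\wp^2+(\wp_0-Z^2)\wp+\wp_0^2+Z^2\wp_0+Z\wp_0'-\tfrac34e_1^2-1 .
$$
Substituting $\wp=-\cos\theta-e_1/2$, we get $2XY=\lambda+b\cos\theta+\cos2\theta$ with $b,\lambda$ as in \eqref{param}. Lemma \ref{dual} gives $\lambda_k(b)=\lambda$.

\textbf{(b).} In scale-invariant form, $b=4(Z^2-\wp_0+e_1)/(e_2-e_3)$. It depends continuously on $\varpi_3/\varpi_1$, so it suffices to find its limits.

Let $\varpi_1=\pi/2$ and $\kappa:=e^{2i\varpi_3}\to0$. The Fourier expansions \cite[\S23.8]{DLMF} give $e_2-e_3\sim16\kappa$ and $e_1-e_2\to1$. For $n=0$ they give $Z=\cot v_0+O(\kappa^2)$ and $\wp_0-e_1=\cot^2v_0+O(\kappa^2)$, so $b\to0$. For $n=1$ we have $\wp_0\le e_2$, so $b\to\infty$.

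Now let $\varpi_3=i\pi/2$ and $\varpi_1\to\infty$. Then $e_1,e_2\to1/3$ and $e_3\to-2/3$. With $\beta:=1-\gamma/\pi$, the characterization of $F$ shows that
$$
F(v)=\sum_{l\in\mathbb Z}(-1)^{nl}\frac{e^{\beta(v+2l\varpi_1)}}{\sinh(v+2l\varpi_1)}\longrightarrow\frac{e^{\beta v}}{\sinh v}.
$$
By \eqref{Fexp}, $Z^2-\wp_0\to\beta^2-1/3$. So $b\to4\beta^2$ for both values of $n$.
\end{proof}

\subsection{The third coefficient}

\begin{proof}[\textbf{Proof of Theorem \ref{main4}}]
\textbf{(a).} With $c_n(t):=\int\bar\zeta^n\,d\rho_t$, Loewner's classical coefficient formulas (see e.g.\ \cite[\S3]{GH20}) read
$$
a_2=-2\int_0^\infty e^{-t}c_1(t)\,dt,\qquad a_3-a_2^2=-2\int_0^\infty e^{-2t}c_2(t)\,dt .
$$
By Theorem \ref{main1}, for real $b$,
$$
V(b):=\max_{\cS_k}\Re(a_3-a_2^2+ba_2)=2\int_0^\infty e^{-2t}\lambda_k(be^t)\,dt .
$$
Indeed, we may choose for $\rho_t$ a maximizer for $\lambda_k(be^t)$ that is symmetric under conjugation. By Lemma \ref{section}, applied on compact time intervals, the choice can be made measurable. In particular the maximum is attained with $a_2$ real. For every $f$,
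$$
\Re(a_3-\alpha a_2^2)\le\Re(a_3-a_2^2)+(1-\alpha)(\Re a_2)^2=\max_{b\in\R}\Big[\Re(a_3-a_2^2+ba_2)-\frac{b^2}{4(1-\alpha)}\Big],
$$
with equality if $a_2$ is real. Since $\cS_k$ is rotation invariant and $V$ is even,
\begin{equation}\label{sup}
\max_{\cS_k}|a_3-\alpha a_2^2|=\sup_{b>0}\Big[V(b)-\frac{b^2}{4(1-\alpha)}\Big].
\end{equation}

Let $I(b)$ be the left side of \eqref{root}. For $b>0$,
$$
V(b)=2b^2\int_b^\infty\lambda_k(s)s^{-3}\,ds=\lambda_k(b)+b^2I(b),\qquad V'(b)=2bI(b).
$$
By convexity, $(\lambda_k(s)-k)/s\le\lambda_k'(s)\le k$. With \eqref{smallb} this shows that $I$ decreases strictly from $+\infty$ to $0$. So \eqref{root} has a unique solution $b$. The supremum in \eqref{sup} is attained there and equals $\lambda_k(b)$.

\textbf{(b).} Let $\alpha=0$ and $k\to0$. Then $b\le4k$, because $I(b)\le k/b$. Put $\ell_k:=\lambda_k/k-1$, so that $0\le\ell_k(s)\le s$ for $s\ge0$. By Lemma \ref{dual} for $\phi=z^2+sz$, the number $\lambda_k(s)/k$ lies between the minimum and the maximum of $\int|s+\zeta|\,d\rho$ over $\mathcal P_k$. All measures in $\mathcal P_k$ tend weakly to $m$ as $k\to0$. Hence
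$$
\ell_k(s)\longrightarrow\ell(s):=\int|s+\zeta|\,dm(\zeta)-1 .
$$
Integrate by parts in \eqref{root}, subtract the quadratic term of \eqref{smallb} on $(0,1)$, and use dominated convergence. This gives
\begin{equation}\label{asym}
\frac1{4k}=2\int_b^\infty\frac{\ell_k(s)}{s^3}\,ds-\frac{\ell_k(b)}{b^2}=\frac{\log(1/b)}{2(1+k)}+C-\frac14+o(1),
\end{equation}
where $C:=\lim_{\eps\to0}\big[2\int_\eps^\infty\ell(s)s^{-3}\,ds-\frac12\log(1/\eps)\big]$.

To evaluate $C$, put $R=|s+e^{i\theta}|$. A primitive of $2Rs^{-3}$ is
$$
-\frac{(1+s\cos\theta)R}{s^2}-\sin^2\theta\,\log\frac{1+s\cos\theta+R}{s}.
$$
Its mean over $\theta$ is $\frac12\log2-\frac14$ at $s=\infty$, and $-\eps^{-2}-\frac34-\frac12\log(2/\eps)+o(1)$ at $s=\eps$. So $C=\frac12+\log2$. Now \eqref{asym} gives $b^2=(16+o(1))e^{-1/k}$, and by \eqref{smallb}
\[
\max_{\cS_k}|a_3|=\lambda_k(b)=k+(4+o(1))\,k\,e^{-1/k}.\qedhere
\]
\end{proof}

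\begin{rem}
If all probability measures are admitted in \eqref{lambda}, the maximum is $1+b^2/8$ for $0\le b\le4$ and $b-1$ for $b\ge4$. Equation \eqref{root} then returns the classical Fekete--Szeg\H{o} bound $1+2e^{-2\alpha/(1-\alpha)}$ for $\cS$ when $0\le\alpha<1$.
\end{rem}

\end{document}
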